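\documentclass{amsart}

\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[english]{babel}
\usepackage[all]{xy}
\usepackage{hyperref}

\title{The Number of Stabilizations Needed to Fiber a Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\id}{id}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\DIFF}{\mathrm{DIFF}}
\newcommand{\Wall}{\mathrm{Wall}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\RR}{\mathbb{R}}
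\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bD}{\mathbf{D}}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(}\theenumi\textup{)}}

\begin{document}

\begin{abstract}
If a map between manifolds fibers stably, how many stabilizations does it need? For a map from a compact smoothable manifold to a closed $k$-manifold we show that $k+6$ always suffice, whatever the dimension of the source, and that $k-9$ in general do not. The main ingredient is an integral stability theorem for concordances: in even dimension $e\geq 6$, the map to the stable concordance space is $(e-5)$-connected.
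\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suppose that a map $f\colon M\to B$ of manifolds becomes homotopic to a fiber bundle projection once $M$ has been multiplied by a disk. How large does the disk have to be? Over the circle, the fibering problem for high-dimensional closed manifolds was solved without any disk by Browder-Levine \cite{BL66} and Farrell \cite{Far}. Other bases were studied by Casson \cite{Cas}, Quinn \cite{Qui} and Burghelea-Lashof-Rothenberg \cite{BLR}, using surgery and concordance theory. Building on Dwyer-Weiss-Williams \cite{DWW}, Steimle \cite{Ste} found a complete set of obstructions over every base, at the price of allowing a disk of unspecified dimension. In this paper we determine that dimension up to an additive constant.

To be precise, say that a map \emph{fibers} if it is homotopic to the projection of a bundle of compact topological manifolds, and write
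\[f_n\colon M\times D^n\to M\xrightarrow{f}B.\]
Then $f$ \emph{stably fibers} if some $f_n$ fibers. Two bundle projections homotopic to $f_n$ and $f_{n'}$ are \emph{equivalent} if, after further stabilization, they differ by a homeomorphism homotopic to the identity. Let $p$ be the fibration associated with $f$. By \cite[Theorem 1.1]{Ste}, $f$ stably fibers if and only if the fibers of $p$ are finitely dominated and two obstructions vanish:
\begin{itemize}
\item the parametrized Wall obstruction $\Wall(p)$, in the twisted cohomology of $B$ with coefficients in the Whitehead spectrum of the fiber;
\item the torsion obstruction $o(f)$, in a quotient of $\mathrm{Wh}(\pi_1M)$.
\end{itemize}
We show that these obstructions are already complete for an explicit $f_n$.

\begin{thm}[Existence]\label{thm:existence}
Let $f\colon M\to B$ be a map from a compact topological manifold to a closed topological manifold of dimension $k\geq 1$. Assume that the stable tangent bundle of $M$ admits a vector bundle structure; for instance, $M$ may be smoothable. Let $n=k+6$, or more generally let
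\[n\geq k+3\quad\text{and}\quad \dim M+n\geq 2k+6.\]
Then $f_n$ fibers if and only if the fibers of $p$ are finitely dominated and $\Wall(p)=0$ and $o(f)=0$. In that case every stable fibering of $f$ is equivalent to a fibering of $f_n$.
\end{thm}

\begin{thm}[Sharpness]\label{thm:sharp}
For every $k\geq14$ there is a map $f$ from a closed smooth manifold to a closed topological $k$-manifold which stably fibers, but for which $f_{k-9}$ does not fiber. If $k\equiv2\pmod 4$, one can arrange that $f_{k-6}$ does not fiber.
\end{thm}

Thus the optimal number of stabilizations is $k+O(1)$. Previously an estimate was known only in the ``change of total space'' case, and it grew with $\dim M$; see section \ref{sec:comparison}.

Igusa's stability theorem \cite{Igu} gives a concordance stable range of about a third of the dimension. This is too small for Theorem \ref{thm:existence}, and most of our work goes into enlarging it. Write $C(V)$ for the group of concordances of $V$, and $\calC(V)$ for its stabilization.

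\begin{thm}[Stability]\label{thm:stability}
Let $V$ be a compact smooth manifold of even dimension $e\geq6$. For every even $r$ the stabilization map $C(V)\to C(V\times I^r)$ is $(e-5)$-connected, both for smooth and for topological concordances. Hence so is $C(V)\to\calC(V)$.
\end{thm}

Ranges of this size were known rationally for spin manifolds with fundamental group $1$ or $\ZZ$, by Krannich-Randal-Williams \cite{KRW}, Goodwillie-Krannich-Kupers \cite{GKK} and Lobo Fernandes-Mu\~noz-Ech\'aniz \cite{LFME}. By \cite[Theorem B]{LFME}, applied to $S^1\times D^{e-1}$, the number $e-5$ cannot be raised by more than one.

The proof of Theorem \ref{thm:stability} follows the strategy of Krannich \cite{Kra} and of \cite{KRW,LFME}, which has its roots in work of Waldhausen \cite{Wal82} and Weiss \cite{Wei21}: one compares diffeomorphisms of a handlebody with its self-embeddings and with a general linear group. The main geometric input is a theorem from the preprint \cite{LF} of Lobo Fernandes, which extends Botvinnik-Perlmutter \cite{BP}. The new point is an integral comparison. We build the relevant homotopy fibers from multi-additive functors using only extensions and homotopy colimits, and we then apply a vanishing result in the style of Betley \cite{Bet} and Scorichenko \cite{FP}.

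We do not determine the exact additive constant, and we do not prove Theorem \ref{thm:stability} in odd dimensions. Without the hypothesis on the tangent bundle we obtain only a bound that depends on $\dim M$ (Proposition \ref{prop:nonsmooth}).

Section \ref{sec:prelim} collects the classical results that we use. Section \ref{sec:existence} deduces Theorem \ref{thm:existence} from Theorem \ref{thm:stability}, whose proof occupies sections \ref{sec:homology} to \ref{sec:stability}. Section \ref{sec:examples} contains the examples, including those of Theorem \ref{thm:sharp}.

\section{Concordances and structure spaces}\label{sec:prelim}

A space or spectrum is \emph{$j$-connective} if its homotopy groups vanish in degrees $<j$. So a map is $j$-connected if its homotopy fibers are $j$-connective. Fibers, pull-backs and colimits are meant in the homotopy sense. Corners are rounded where necessary.

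We take $C(V)$ to be the group of automorphisms of $V\times I$ fixed near $V\times0$. This is equivalent to the usual model, and stabilization is given by $\varphi\mapsto\varphi\times\id_I$. The stable space $\calC(V)$ extends to a functor on the homotopy category \cite{Hat,WJR}. For a codimension zero submanifold $V\subset V'$ put
\[\Rel_i(V',V)=\pi_i(BC(V'),BC(V)).\]
If $V'$ is obtained from $V$ by attaching handles of index $\geq3$, this is $\pi_{i-1}$ of the space of concordance embeddings of the cocores. In these terms we have the following results.

\begin{thm}\label{thm:disjunction}
Let $V$ have dimension $e\geq6$, and let $h$, $h'$ be disjoint collections of handles of index $\geq j\geq3$ attached to $V$.
\begin{enumerate}
\item \textup{(Morlet; \cite{BLR}, with Pedersen's appendix for $\TOP$.)} In both categories, $\Rel_i(V\cup h,V)=0$ for $i\leq j-2$. If $W$ is built from a collar of $\partial W$ by such handles, and $W^\circ$ is the complement of the collar, then the map from $\Emb(W^\circ,\operatorname{int}W)$ to the space of block embeddings is $(j-2)$-connected.
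\item \textup{(Morlet's disjunction lemma; \cite{BLR,Goo90}.)} In $\DIFF$, the map $\Rel_i(V\cup h,V)\to\Rel_i(V\cup h\cup h',V\cup h')$ is bijective for $i\leq2j-4$.
\item \textup{(\cite[Theorem A]{GKK}.)} In $\DIFF$, stabilization is bijective on $\Rel_i(V\cup h,V)$ for $i\leq e+j-5$.
\end{enumerate}
\end{thm}

We use the $\pi$-$\pi$ theorem \cite{WallS,KS,Qui} in the following form.

\begin{thm}\label{thm:pipi}
Let $(X,\partial X)$ be a finite Poincar\'e pair of dimension $\geq6$ with $\partial X\to X$ $2$-connected.
\begin{enumerate}
\item Every $\TOP$-reduction of the Spivak fibration is realized by a homotopy equivalence of pairs from a compact manifold.
\item If $X$ is a manifold, the normal invariant is an equivalence from the simple block structure space of the pair to $\map(X,G/\TOP)$, compatibly with products with disks. In particular, a homotopy equivalence of pairs $h\colon(W,\partial W)\to(X,\partial X)$ from a compact manifold, with $\tau(h)=0$ and trivial normal invariant, is homotopic as a map of pairs to a homeomorphism.
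\end{enumerate}
\end{thm}

In (ii) the torsion on the boundary vanishes automatically, by duality.

For a pair $(X,\partial X)$, let $\calS_d(X,\partial X)$ be the moduli space of compact topological $d$-manifolds $W$ with a homotopy equivalence of pairs $(W,\partial W)\to(X,\partial X)$. That is, it is the fiber over $(X,\partial X)$ of the map from $\coprod_W B\TOP(W)$ to the classifying space for pairs of fibrations. Applying $\calS_d$ fiberwise to a pair of fibrations over $B$ gives a fibration over $B$. Its sections classify bundles of compact $d$-manifolds with a fiber homotopy equivalence to the given pair; compare \cite[section 2]{Ste2}. Unlike in \cite{Ste}, the homotopy type of the boundary is prescribed. This is what will make our estimates independent of the dimension of the fiber.

\section{Proof of Theorem \ref{thm:existence}}\label{sec:existence}

In this section we assume Theorem \ref{thm:stability} and work in $\TOP$. Products with $D^r$ are products of pairs.

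\begin{prop}\label{prop:destab}
Let $k\geq1$, let $d\geq k+5$ be odd and let $r>0$ be even. Let $(X,\partial X)$ be a pair of CW homotopy type with $\partial X\to X$ $(k+1)$-connected. Let $W'$ be a point of the target of
\[\sigma\colon\calS_d(X,\partial X)\to\calS_{d+r}\bigl((X,\partial X)\times D^r\bigr)\]
whose stable tangent bundle admits a vector bundle structure. Then the fiber of $\sigma$ over $W'$ is $k$-connective.
\end{prop}

\begin{proof}
We may assume that $X$ is connected. It is homotopy finite, being equivalent to $W'$. The chain complex of the universal cover of $(X,\partial X)$ is the $r$-fold desuspension of that of $(W',\partial W')$. Hence the chain complex of the universal cover of $\partial X$ is equivalent to a finite free one, and $\partial X$ is homotopy finite by \cite{WallF}. Desuspending the fundamental class of $W'$ makes $(X,\partial X)$ a finite Poincar\'e pair of dimension $d\geq7$.

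We first show that exactly one component maps to that of $W'$. Realize the reduction of the Spivak fibration given by $W'$ by some $W\in\calS_d(X,\partial X)$, using Theorem \ref{thm:pipi}(i). After attaching an $h$-cobordism to $\partial W$ we may assume that $W\to W'$ is simple. By Theorem \ref{thm:pipi}(ii), $\sigma(W)$ then lies in the component of $W'$. If the same is true of $W_1$, then $W_1\to W$ has trivial torsion and normal invariant, since both are unchanged by $\sigma$. So $W_1$ lies in the component of $W$.

This component fibers over a component of the simple block structure space, with fiber $\widetilde\TOP(W)/\TOP(W)$. On block structure spaces $\sigma$ is an equivalence, again by Theorem \ref{thm:pipi}(ii). It remains to show that the right-hand map in the following square is $k$-connected:
\[\xymatrix{
BC(\partial W)\ar[r]\ar[d] & \widetilde\TOP(W)/\TOP(W)\ar[d]\\
BC(\partial(W\times D^r))\ar[r] & \widetilde\TOP(W\times D^r)/\TOP(W\times D^r).
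}\]
Here $C(\partial W)$ is viewed as the group of homeomorphisms of $W$ fixed on the complement $W^\circ$ of a collar, and its block version is contractible. Both vertical maps are induced by $\varphi\mapsto\varphi\times\id$.

Since $(W,\partial W)$ is $(k+1)$-connected and $k+1\leq d-4$, the manifold $W$ is built from a collar of $\partial W$ by handles of index $\geq k+2$ \cite{WallG}. The same follows for $W\times D^r$. Compare the isotopy extension fibration
\[C(\partial W)\to\TOP(W)\to\Emb(W^\circ,\operatorname{int}W)\]
with its block version. By Theorem \ref{thm:disjunction}(i), both horizontal maps are $k$-connected. The left-hand map is the composite
\[BC(\partial W)\to BC(\partial W\times D^r)\to BC(\partial(W\times D^r)).\]
The manifold $\partial W$ has even dimension $d-1\geq6$, and it is smoothable by the hypothesis on $W'$ \cite{KS}. So the first map is $(d-5)$-connected by Theorem \ref{thm:stability}, and $d-5\geq k$. The second map is $k$-connected by Theorem \ref{thm:disjunction}(i), as $W\times S^{r-1}$ is attached by handles of index $\geq k+2$. Three sides of the square are therefore $k$-connected, and so is the fourth.
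\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
By \cite[Theorem 1.1]{Ste} it suffices to show that any bundle projection $g$ homotopic to some $f_N$ is equivalent to a fibering of $f_n$. We may assume that $B$ is connected and $M$ is non-empty. Put $m=\dim M$, and let $(F,F_\partial)$ be the pair of homotopy fibers of $(M,\partial M)\to B$.

As $B$ is closed, $\partial(M\times D^N)$ is the fiberwise boundary of $g$. So the fiber $W'$ of $g$ satisfies $(W',\partial W')\simeq(F,F_\partial)\times D^N$. Its mod $2$ fundamental class shows that $H_{m-k}(F,F_\partial;\ZZ/2)\neq0$. Hence $m\geq k$, and $n=k+6$ does satisfy the two inequalities of the theorem.

Replacing $n$ by $n-1$ if necessary, we may assume that
\[n\geq k+2,\qquad d:=m+n-k\ \text{ is odd},\qquad d\geq k+5.\]
After stabilizing $g$ we may assume that $r=N-n$ is positive and even. Convert $(M\times D^n,\partial)\to B$ into a pair of fibrations. Its fiber is $(X,\partial X)=(F,F_\partial)\times D^n$. The homotopy fibers of $\partial X\to X$ are joins with $S^{n-1}$, so this map is $(n-1)$-connected.

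The bundle $g$ defines a section of the fibration with fiber $\calS_{d+r}((X,\partial X)\times D^r)$. The stable tangent bundle of $W'$ is restricted from $M$, so Proposition \ref{prop:destab} applies along this section. Since $B$ has the homotopy type of a $k$-dimensional complex, the section lifts through $\sigma$ up to homotopy. We obtain a bundle $q\colon E\to B$ of compact $d$-manifolds and a homotopy equivalence of pairs
\[h\colon(E,\partial E)\to(M\times D^n,\partial),\qquad f_nh\simeq q,\]
such that $h\times\id_{D^r}$ is homotopic, as a map of pairs, to a bundle homeomorphism $\Phi$ from the stabilization of $q$ to $g$.

In particular $h$ has trivial torsion and normal invariant. By Theorem \ref{thm:pipi}(ii) it is homotopic to a homeomorphism $h'$. Then $qh'^{-1}$ is a fibering of $f_n$, and $\Phi\circ(h'^{-1}\times\id)$ is an equivalence from its stabilization to $g$.
\end{proof}

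\section{Stable homology of general linear groups}\label{sec:homology}

Let $W$ be a connected pointed space, and put $G=\Omega W$, $R=\Sigma^\infty_+G$ and $\Lambda=\pi_0R=\ZZ[\pi_1W]$. Let $\calG_g$ be the classifying space of those automorphisms of the $R$-module $R^g$ whose Whitehead torsion vanishes, and let $\calG=\hocolim_g\calG_g$. A \emph{local system} on a space $Y$ is a parametrized spectrum $T$ over $Y$; we write $T_{hY}$ for its colimit. Modules over $\pi_1Y$ are regarded as Eilenberg-MacLane local systems.

\begin{defn}
Let $\calP$ be the $\infty$-category of finitely generated free $R$-modules. Let $T$ be a functor from $\calP^a\times(\calP^{op})^b$ to connective spectra which preserves finite sums in each variable. Its value at $(R^g,\dots,R^g)$ is a local system on $\calG_g$. The inclusion $R^g\to R^{g+1}$ and the projection back give transition maps. The colimit over $g$, a local system on $\calG$ again denoted by $T$, is called a \emph{monomial of type $(a,b)$}. If it is concentrated in degree $0$, we call it a \emph{monomial module}.
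\end{defn}

Homotopy groups and connective covers of monomials are monomials of the same type. Types add under smash products. For discrete rings the next lemma is closely related to the theorems of Betley and Scorichenko \cite{Bet,FP}; we give a direct proof.

\begin{lem}\label{lem:vanishing}
If $T$ is a monomial of type $(a,b)$ with $a\neq b$, then $T_{h\calG}\simeq0$.
\end{lem}

\begin{proof}
Take homology with coefficients in a prime field, and let $h_*(g)$ be the homology of $T(R^g,\dots,R^g)_{h\calG_g}$. We show by induction on $s$ that each $x\in h_s(g)$ dies under stabilization in $g$. This suffices, since $T_{h\calG}$ is connective. Block sum gives products $h_*(g)\otimes H_*(\calG_{g'})\to h_*(g+g')$, and stabilization is the product with the class of a point. Permutation matrices have trivial torsion, so if $x$ dies then so does every product $x\cdot y$.

Put $t=\max(a,b)+2$. Vectors $v_1,\dots,v_a\in\ZZ^t$ and covectors $\phi_1,\dots,\phi_b$ determine natural maps $P\to P^{t}$ and $P^{t}\to P$ for $P\in\calP$. Together with the map $\calG_g\to\calG_{gt}$, $P\mapsto P^t$, they induce
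\[\delta(v_1,\dots,v_a;\phi_1,\dots,\phi_b)\colon h_*(g)\to h_*(gt).\]
This is multilinear in the $v_i$ and $\phi_i$. It is also invariant under elementary matrices, since these give natural automorphisms of $P^t$ with trivial torsion.

We claim that $\delta_1=\delta(e_1,\dots,e_1;e_1^*,\dots,e_1^*)$ is zero. By symmetry assume $a>b$. We compute in the coinvariants of $(\ZZ^t)^{\otimes a}\otimes(\ZZ^{t*})^{\otimes b}$. Let $\tau$ be a tensor of basis elements in which the index $j$ does not occur, and choose a slot of $\tau$ containing a vector $e_i$. Change this slot to $e_j$ and apply the elementary matrix $e_j\mapsto e_j+e_i$, $e_i^*\mapsto e_i^*-e_j^*$.

If $e_i^*$ does not occur in $\tau$, the resulting relation reads $\tau=0$. Thus, as long as some index is unused, a basis tensor vanishes if it contains a vector without its dual. Symmetrically, it vanishes if it contains a covector without its dual. In general the relation therefore expresses $\tau$ through tensors with $e_j$ in the chosen slot and with the other vector slots unchanged. Starting from $e_1^{\otimes a}\otimes e_1^{*\otimes b}$, do this for each vector slot in turn, with $j=2,\dots,a+1$. The resulting tensors contain $a>b$ distinct vectors and do not use the index $a+2$. So they vanish, which proves the claim.

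On the other hand, $\delta_1$ factors through the diagonal $\calG_g\to\calG_g\times\calG_g^{t-1}$. The K\"unneth formula gives
\[0=\delta_1(x)=x\cdot[\mathrm{pt}]+\textstyle\sum x'\cdot y\]
with all $x'$ of degree $<s$. The $x'$ die by induction, so $x$ dies.
\end{proof}

For the rest of this section fix an integer $u\geq1$ and a connected space $\calM$ with a map to $\calG$. Monomials are pulled back to $\calM$ without change of notation.

\begin{defn}
Let $\calN$ be the smallest class of local systems on $\calM$ which is closed under colimits and extensions and contains
\begin{enumerate}
\item the monomials of type $(0,2j)$ with $j\geq1$,
\item the $u$-connective monomials of type $(a,b)$ with $a+b$ odd,
\item all $2u$-connective local systems.
\end{enumerate}
Define $\calN^+$ in the same way, allowing also the constant connective local systems.

A pointed connected space $F$ parametrized by $\calM$ is \emph{negligible} if $\Sigma^{-1}\Sigma^\infty F\in\calN$, and \emph{admissible} if $\Sigma^{-1}\Sigma^\infty F\in\calN^+$. If $Y\to Z$ is a map of connected spaces under $\calM$, its fibers form a pointed space parametrized by $\calM$. We call the map negligible (admissible) if it is a finite composite of maps with negligible (admissible) fibers.
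\end{defn}

Inspection of the generators shows that $\calN\wedge\calN^+\subset\calN$. For example, the smash product of two generators of kind (ii) is of kind (iii).

\begin{prop}\label{prop:tower}
Suppose that $\calM\to\calG$ is admissible. If $\calM\to Y$ is admissible and $Y\to Z$ is negligible, then $H_i(Y;\ZZ)\to H_i(Z;\ZZ)$ is bijective for $i\leq2u$.
\end{prop}

\begin{proof}
For a connected space $Y$ under $\calM$, let $s(Y)\in[0,2u]$ be maximal such that $T_{hY}$ is $s(Y)$-connective for every local system $T$ on $Y$ whose pull-back to $\calM$ lies in $\calN$.

Let $Y\to Z$ have admissible fiber $F$. Let $\bar F$ be the local system on $Z$ given by the fiber of the augmentation $\Sigma^\infty_+F\to\mathbb S$. Its pull-back to $\calM$ is $\Sigma^\infty F$. For any local system $T$ on $Z$ there is a fiber sequence
\begin{equation}\label{eq:fiberseq}
(T\wedge\bar F)_{hZ}\to T_{hY}\to T_{hZ}.
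\end{equation}
If $T$ pulls back into $\calN$, then so does $T\wedge\Sigma^{-1}\bar F$, and the first term is $(s(Z)+1)$-connective. Hence $s(Z)\geq\min\{s(Y),s(Z)+2\}$, that is, $s(Z)\geq s(Y)$.

Apply this along a tower from $\calM$ to $\calG$ with admissible fibers. Let $T$ be a generator of kind (i) or (ii). Then $T_{h\calG}\simeq0$ by Lemma \ref{lem:vanishing}, so \eqref{eq:fiberseq} shows that $T_{h\calM}$ is $(s(\calM)+1)$-connective. Generators of kind (iii) have $2u$-connective colimit. It follows that $s(\calM)\geq\min\{s(\calM)+1,2u\}$, so $s(\calM)=2u$.

Consequently $s(Z)=2u$ whenever $\calM\to Z$ is admissible. If moreover $Y\to Z$ has negligible fiber, then \eqref{eq:fiberseq} with $T=\mathbb S$ shows that $\Sigma^\infty_+Y\to\Sigma^\infty_+Z$ has $(2u+1)$-connective fiber. The proposition follows.
\end{proof}

To recognize negligible spaces, call a pointed space $K$ parametrized by $\calM$ \emph{small} if it is $u$-connective and $\Sigma^\infty K\in\calN$.

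\begin{lem}\label{lem:recognition}
\begin{enumerate}
\item Every $2u$-connective space is small, and so is $\Omega^\infty T$ for $u$-connective $T\in\calN$. If fiber and base of a fibration are small, so is the total space.
\item If $F$ is connected and $\Omega F$ is small, then $F$ is negligible.
\item Let $Q$ be a monomial module. Then $K(Q,i)$ is negligible if $Q$ has type $(0,2)$ and $i\geq1$, or if $Q$ has type $(1,0)$ or $(0,1)$ and $i\geq u+1$. If $Q$ is any module with trivial action, $K(Q,i)$ is admissible for $i\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The map $\Sigma^\infty\Omega^\infty T\to T$ has $2u$-connective fiber. For a fibration $K'\to K\to K''$ of $u$-connective spaces, the map $K/K'\to K''$ has the $2u$-connective fiber $K'*\Omega K''$.

(ii) The map $\Sigma\Omega F\to F$ has $(2u+2)$-connective cofiber.

(iii) The second case follows from (i) and (ii), and the last is clear. In the first case put $T=\Sigma^iQ$. The Goodwillie tower of $\Sigma^\infty\Omega^\infty T$ has layers $(T^{\wedge j})_{h\Sigma_j}$, and the map to its $j$-th stage has $(j+1)$-connective fiber \cite{AK}. Now $\Sigma^{-1}T^{\wedge j}$ is a monomial of type $(0,2j)$, and $\calN$ is closed under homotopy orbits.
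\end{proof}

We will combine (iii) with Moore-Postnikov towers, refined along invariant filtrations of the homotopy groups of the fiber. Only degrees $\leq2u$ matter, because a $(2u+1)$-connective fiber is negligible.

\section{Moduli spaces of handlebodies}\label{sec:handlebodies}

In this section all manifolds are smooth. Fix $l\geq3$, put $u=l-2$, and let $W=W_0\times I$ be a compact connected manifold of dimension $2l$. Let $\theta=TW\oplus\RR$. A \emph{$\theta$-structure} on a $(2l+1)$-manifold is a bundle map from its tangent bundle to $\theta$; in particular it includes a map to $W$.

Let $U=(W\times I)\,\natural\,(S^l\times D^{l+1})$, the sum being formed on the side $(W_0\times1)\times I$. With its standard $\theta$-structure, $U$ is a cobordism from $W$ to $W$. Put $N_0=W\times I$ and $N_{g+1}=N_g\cup_WU$. The boundary of $N_g$ consists of the outgoing end $W$ and of its complement
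\[\partial^hN_g\cong W\,\sharp\,g(S^l\times S^l).\]
All diffeomorphisms, embeddings and immersions of $N_g$ will be the identity on a small collar of the end $W$.

The $\theta$-structure makes $N_g$ a retractive space over $W$, equivalent to $W\vee\bigvee^gS^l$. The fiber $\hat N_g$ of $N_g\to W$ is the pointed $G$-space $\bigvee^gG_+\wedge S^l$, so $\Sigma^{-l}\Sigma^\infty\hat N_g\simeq R^g$. Write $H=H_l(N_g,W;\Lambda)\cong\Lambda^g$. We consider the following connected spaces:
\begin{itemize}
\item $\calM_g$, the component of $N_g$ in the moduli space of $\theta$-manifolds relative to $W$;
\item $\calE^r_g$, the classifying space of the self-embeddings of $N_g\times D^r$ which are simple homotopy equivalences, each equipped with a homotopy from the pulled-back $\theta\oplus\RR^r$-structure to the given one;
\item $\calA_g$, the classifying space of the simple homotopy automorphisms of $N_g$ over and under $W$.
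\end{itemize}
Gluing on $U$ and passing to the colimit over $g$, we obtain a tower
\[\calM\to\calE^0\to\calE^1\to\dots\to\calA\to\calG.\]

By Smale-Hirsch theory, replacing embeddings by immersions in the definition of $\calE^r_g$ gives $\calA_g$. By general position, the map from embeddings to immersions of $N_g\times D^r$ is $r$-connected. So the fiber of $\calE^r\to\calA$ is $(r+1)$-connective. Also $\pi_1\calA\cong\pi_1\calG$.

The complement of a self-embedding of $N_g$ that is a simple homotopy equivalence is an $s$-cobordism on $\partial^hN_g$. Such an embedding is therefore isotopic to a diffeomorphism. By isotopy extension, $\calM_g\to\calE^0_g$ has fiber $BC(\partial^hN_g)$. In particular all maps in the tower have connected fibers, and $\pi_1\calM\to\pi_1\calG$ is onto.

All constructions below are natural in $\theta$-diffeomorphisms and compatible with gluing on $U$. They therefore define parametrized objects over $\calM$, and we drop $g$ from the notation. Gluing on $U$ extends maps by the identity, and sections by the trivial section. So it acts by the inclusion on covariant variables and by the projection on contravariant ones, as the definition of a monomial requires.

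\begin{prop}\label{prop:negligible}
The map $\calE^0\to\calG$ is negligible.
\end{prop}

\begin{proof}
The fiber of $\calE^{2u}\to\calA$ is $(2u+1)$-connective. It remains to treat $\calA\to\calG$ and the maps $\calE^r\to\calE^{r+1}$.

\emph{Step 1: homotopy automorphisms.} The loop space of the fiber of $\calA\to\calG$ is the fiber, over the canonical map, of
\[\map^G_*(\hat N,\hat N)\to\map^G_*(\hat N,\Omega^\infty\Sigma^\infty\hat N).\]
The second Goodwillie approximation of the identity functor \cite{Goo03} is a natural principal fibration over $\Omega^\infty\Sigma^\infty\hat N$ with fiber $\Omega^{\infty+1}(\Sigma^\infty\hat N^{\wedge2})_{h\Sigma_2}$. The map from $\hat N$ to it is $(3l-2)$-connected. So our loop space maps, with $(2l-2)$-connective fiber, to $\Omega^\infty$ of
\[\Hom_R\bigl(\Sigma^\infty\hat N,\Sigma^{-1}\Sigma^\infty\hat N\wedge\hat N\bigr)_{h\Sigma_2}.\]
These are the homotopy orbits of an $(l-1)$-connective monomial of type $(2,1)$. By Lemma \ref{lem:recognition}, $\calA\to\calG$ is negligible.

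\emph{Step 2: embedding calculus.} Let $F$ be the fiber of $\calE^r\to\calE^{r+1}$. Write $\overline\Emb$ for the fiber of $\Emb\to\Imm$ over the inclusion. Restriction to $N\times0$ identifies $\Omega F$ with the fiber of
\[\overline\Emb(N,N\times\RR^r)\to\overline\Emb(N,N\times\RR^{r+1}).\]

We recall the following from \cite{Wei99,GW,GK}, for a target of dimension $d\geq 2l+1$. As $N$ has only $l$-handles relative to $W$, the map $\Emb\to T_j\Emb$ is $(j(d-l-2)+1-l)$-connected, and $T_1\Emb\simeq\Imm$. For $j\geq2$, the fiber of $T_j\Emb\to T_{j-1}\Emb$ is a space of sections of a pointed fibration $Z_j$ over the unordered configuration space of $j$ points in $N$. The sections are trivial near the fat diagonal $\Delta\subset N^j$ and near the set $\partial\subset N^j$ of tuples with a coordinate in $W$. The fiber of $Z_j$ at a configuration $x$ is the total fiber of the cube $S\mapsto\Emb(S,\text{target})$, $S\subset x$. It is $((j-1)(d-2)+1)$-connective.

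Let $Z_j'$ be the fiber of the map from $Z_j$ for $N\times\RR^r$ to $Z_j$ for $N\times\RR^{r+1}$, and let $L_j$ be the corresponding section space. Then $\Omega F$ maps, with $(2l-2)$-connective fiber, to the total space of a fibration with base $L_2$ and fiber $L_3$. The fibers of $Z_2'$ are $(2l+r)$-connective, and those of $Z'_3$ are $(4l-1)$-connective. The pair $(N^j,\Delta\cup\partial)$ has homotopy dimension $\leq jl$. For a $\Lambda^{\otimes j}$-module $Q$, the cochain spectrum of $(N^j,\partial)$ is
\begin{equation}\label{eq:cochains}
C^*(N^j,\partial;Q)\simeq\Sigma^{-jl}\Hom_{\Lambda^{\otimes j}}(H^{\otimes j},Q).
\end{equation}

\emph{Step 3: $L_3$ is small and $(u+1)$-connective.} The connectivity is clear. Filter $Z_3'$ by its fiberwise Postnikov tower and put $Q_i=\pi_iZ_3'$, $i\geq4l-1$. The corresponding piece of $L_3$ is $\Omega^\infty$ of
\begin{equation}\label{eq:cubic}
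\Sigma^iC^*(N^3,\Delta\cup\partial;Q_i)^{h\Sigma_3}\simeq\Sigma^iC^*(N^3,\Delta\cup\partial;Q_i)_{h\Sigma_3}.
\end{equation}
The norm map is an equivalence here because the pair is, up to homotopy, a finite free relative $\Sigma_3$-complex. The degrees $i\geq5l-4$ together contribute a $2u$-connective space.

For $i<5l-4$, the coefficients $Q_i$ are the same as for the collar of $W$. Indeed, take a configuration in the collar. Then the fiber of $Z_3$ is the total fiber of the square obtained by removing subsets of two given points from the target. Filling in the two points and attaching the $l$-handles to the collar gives a strongly cocartesian $3$-cube. Its initial maps are $(d-1)$-, $(d-1)$- and $(l-1)$-connected, so it is $(5l-3)$-cartesian \cite[Theorem 2.3]{Goo92}. Since the collar is fixed, $Q_i$ is constant over $\calM$.

Now $\Sigma^iC^*(N^3,\Delta\cup\partial;Q_i)$ is an extension of $\Sigma^iC^*(N^3,\partial;Q_i)$ by $\Sigma^{i-1}C^*(\Delta,\Delta\cap\partial;Q_i)$. By \eqref{eq:cochains}, the former is an $(l-1)$-connective monomial of type $(0,3)$. The latter is $(2l-2)$-connective, as $(\Delta,\Delta\cap\partial)$ has homotopy dimension $\leq2l$. So \eqref{eq:cubic} lies in $\calN$, and $L_3$ is small by Lemma \ref{lem:recognition}(i).

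\emph{Step 4: the quadratic layer.} Let $Z_2$ refer to the target $N\times\RR^r$. Two points of $N\times\RR^r\times\RR$ are distinct if and only if they differ in $N\times\RR^r$ or in $\RR$. So passing from $r$ to $r+1$ replaces $Z_2$ by its fiberwise join with $\Sigma_2$. In other words, the stabilization map is the inclusion $Z_2\to S^\sigma\wedge Z_2$, where $\sigma$ is the sign representation. Its stable fiber is $\Sigma_{2+}\wedge\Sigma^\infty Z_2$, whose sections are the sections of $\Sigma^\infty Z_2$ over the \emph{ordered} configuration space. By Freudenthal's theorem we obtain a map with $(2l-1)$-connective fiber
\[L_2\to\Omega^\infty\bD,\qquad\bD=\Gamma(N^2,\Delta\cup\partial;\calT_N).\]
Here $\Gamma$ denotes the spectrum of relative sections, and $\calT_N$ extends $\Sigma^\infty Z_2$ over $N^2$ as follows. The cofiber of the inclusion of the configuration space is the Thom space of the normal bundle of the diagonal. So $\calT_N(x,y)$ is the desuspended Thom spectrum of $TN\oplus\RR^r$ over the space of paths in $N$ from $x$ to $y$. It is $(2l+r)$-connective.

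Using $\theta$ in place of $TN$, the same formula defines $\calT_X$ for every retractive space $X$ over $W$. The $\theta$-structure gives a map from $\calT_N$ to the pull-back of $\calT_W$. Its fiber $\tilde\calT$ is $(3l-1)$-connective. Put
\[\bD^0=\Gamma(N^2,\partial;\calT_W)=\Hom_{R\wedge R}(\Sigma^\infty\hat N\wedge\Sigma^\infty\hat N,\calT_W).\]
This is an $r$-connective monomial of type $(0,2)$. The fiber of $\bD\to\bD^0$ is an iterated extension of
\[\Sigma^{-1}\Gamma(N,W;\tilde\calT|_\Delta),\qquad\Sigma^{-1}\Gamma(N,W;\calT_W|_\Delta),\qquad\Gamma(N^2,\partial;\tilde\calT).\]
All three are $(l-1)$-connective, and we claim that they lie in $\calN$. The first is $(2l-2)$-connective. The second is a monomial of type $(0,1)$. By \eqref{eq:cochains}, the third has a Postnikov filtration with pieces
\[\Sigma^{i-2l}\Hom_{\Lambda\otimes\Lambda}(H\otimes H,\pi_i\tilde\calT),\]
of which only those with $i-2l<2u$ matter. We have $\pi_i\tilde\calT=\pi^s_{i-2l-r}(\Omega N,\Omega W)$. Since $\Omega N\simeq G\times\Omega\hat N$, and $\Sigma^\infty\Omega\hat N\to\Sigma^{-1}\Sigma^\infty\hat N$ has $(2l-2)$-connective fiber, this functor of the retractive space $N$ takes wedges to direct sums in the range in question. The homotopy category of the retractive spaces $W\vee\bigvee S^l$ is the category of finitely generated free $\Lambda$-modules. So $\pi_i\tilde\calT$ is an additive functor of $H$, and the pieces are monomials of type $(1,2)$. This proves the claim.

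\emph{Step 5: conclusion.} By Steps 2--4 and Lemma \ref{lem:recognition}(i), the fiber of $\Omega F\to\Omega^\infty\bD^0$ is small and $(u+1)$-connective. Hence $\pi_iF\cong\pi_{i-1}\bD^0$ is a monomial module of type $(0,2)$ for $1\leq i\leq u$.

For $i=1$ we must check that this bijection respects the group structures. Both sides vanish unless $r=0$. In that case $\pi_0L_2$ is a torsor, by difference classes, over the degree $2l$ cohomology of the configuration pair with coefficients in $\pi_{2l}Z_2'$, which is $\pi_0\bD^0$. Left multiplication by an element of $\Omega F$ is given by postcomposition with an embedding. This is natural in open subsets of the source, so it acts on $L_2$ through a fiberwise self-map of $Z_2'$. The embedding comes with a regular homotopy to the identity, so this self-map is the identity on $\pi_{2l}$ of the fibers. It therefore preserves difference classes and acts on $\pi_0L_2$ by a translation, as required.

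Finally, the loop space of the $(u+1)$-connective cover of $F$ fibers, with small fiber, over $\Omega^\infty$ of the $u$-connective cover of $\bD^0$. So it is small. By Lemma \ref{lem:recognition}(ii),(iii), the first $u$ Moore-Postnikov steps of $\calE^r\to\calE^{r+1}$ have negligible fibers, and so does the remaining map.
\end{proof}

We turn to the fiber $BC(\partial^hN)$ of $\calM\to\calE^0$. It receives a map from $\calM_0\simeq BC(W)$, induced by the inclusion $W\subset\partial^hN$. Write $\Rel_i=\Rel_i(\partial^hN,W)$, in the colimit over $g$.

\begin{prop}\label{prop:concordance}
For $i\leq2u$ there is an exact sequence of $\pi_1\calM$-modules
\[\pi_iBC(W)\to\pi_iBC(\partial^hN)\to\Rel_i\to0,\]
whose first map is injective for $i<2u$. The action on $\pi_iBC(W)$ is trivial. The module $\Rel_i$ vanishes for $i\leq u$, is an extension of monomial modules of types $(1,0)$ and $(0,1)$, and has vanishing coinvariants. In particular $\calM\to\calG$ is admissible.
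\end{prop}

\begin{proof}
Since $W=W_0\times I$, the group $\pi_0C(W)$ is abelian, and the inclusion $W\subset\partial^hN$ is isotopic to an embedding into a small collar of $W_0\times0\subset\partial(\partial^hN)$. All our diffeomorphisms are the identity there. Using this embedding, the long exact sequence of the pair is equivariant, with trivial action on $\pi_*BC(W)$.

The manifold $\partial^hN$ is obtained from $W$ by attaching $2g$ trivial $l$-handles. By Theorem \ref{thm:disjunction}(i), $\Rel_i=0$ for $i\leq u$. By part (iii), for $i\leq2u$ the group $\Rel_i$ agrees with its stable version. That is the value at $X=\partial^hN$ of the functor
\[X\mapsto\ker\bigl(\pi_iB\calC(X)\to\pi_iB\calC(W)\bigr)\]
on the homotopy category of retractive spaces $W\vee\bigvee S^l$. By part (ii) this functor is additive for $i\leq2l-4=2u$. So $\Rel_i$ is an additive functor of $H_l(\partial^hN,W;\Lambda)$. There is a natural exact sequence of free $\Lambda$-modules
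\[0\to H_{l+1}(N,\partial^hN;\Lambda)\to H_l(\partial^hN,W;\Lambda)\to H\to0,\]
whose first term is the dual of $H$ by Poincar\'e duality. This gives the description of $\Rel_i$ as an extension.

Its coinvariants vanish by Lemma \ref{lem:vanishing}, because $\pi_1\calM\to\pi_1\calG$ is onto. Hence the boundary maps $\Rel_i\to\pi_{i-1}BC(W)$ are zero for $i\leq2u$, which gives the exact sequence. Now $\calM\to\calE^0$ is admissible by Lemma \ref{lem:recognition}(iii), and the last claim follows from Proposition \ref{prop:negligible}.
\end{proof}

\section{Proof of Theorem \ref{thm:stability}}\label{sec:stability}

We keep the notation of section \ref{sec:handlebodies}. Let $\Cob_\theta$ be the cobordism category of $(2l+1)$-dimensional $\theta$-manifolds with free boundary. The manifolds $N_g$ are morphisms from $\emptyset$ to $W$.

\begin{thm}[{Lobo Fernandes \cite[Theorem B]{LF}}]\label{thm:LF}
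The canonical map from $\calM$ to the space of paths from $\emptyset$ to $W$ in $B\Cob_\theta$ is acyclic onto a path component $\calQ$.
\end{thm}

This is the case of loc.~cit.\ in which the tangential structure of pairs is $(W,S(\theta))$, with $S(\theta)$ the sphere bundle; such a structure is the same as a $\theta$-structure. The hypotheses there are that $l\geq3$, that $S(\theta)$ is connected, that $(W,S(\theta))$ is $1$-connected, that $\partial W\neq\emptyset$, and that the maps $\partial^hN_g\to S(\theta)$ and $N_g\cup_{\partial^hN_g}S(\theta)\to W$ are $l$- and $(l+1)$-connected, respectively. They hold because $S(\theta)\to W$ is $2l$-connected, $\partial^hN_g\to W$ is $l$-connected, and $N_g$ is obtained from $\partial^hN_g$ by attaching $(l+1)$-cells.

Sending a cobordism to its $R$-module of chains relative to the outgoing end defines a map from the nerve of $\Cob_\theta$ to Waldhausen's $S_\bullet$-construction. Its loop map $b\colon\Omega B\Cob_\theta\to A(W)$ is the B\"okstedt-Madsen map \cite{BM,RS}. On $\calM_g$ it is the composite of $\calM_g\to\calG_g$ with the canonical map to $K$-theory, given by the module $\Sigma^lR^g$. The cofiber sequence of modules associated with a composite $N\cup_WU$ splits naturally in $N$, because $U$ contains $W\times I$. So we get a commutative square
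\[\xymatrix{
\calM\ar[r]\ar[d]&\calQ\ar[d]^b\\
\calG\ar[r]&\calG^+.
}\]
Here $\calG^+$ is the covering space of a component of $A(W)$ whose fundamental group is the image of $\pi_1\calG$. The lower map is acyclic, by the plus construction description of $A(W)$ \cite{Wal85}.

Let $J$ be the fiber of $b\colon\calQ\to\calG^+$. It is connected, since $\pi_1\calM\to\pi_1\calG$ is onto. As $b$ comes from a loop map, this is a principal fibration, and $\pi_1\calQ$ acts trivially on $\pi_*J$. Since $\calG_0$ is contractible, the square gives a map
\[\rho\colon BC(W)\simeq\calM_0\to J.\]

\begin{prop}\label{prop:rho}
The map $\rho$ is $2u$-connected.
\end{prop}

\begin{proof}
Put $\bar\calE=\calE^0\times_{\calG^+}\calQ$ and $\bar\calG=\calG\times_{\calG^+}\calQ$, and consider
\[\calM\to\bar\calE\to\bar\calG\to\calQ.\]
The last map and the composite are acyclic, so $\calM\to\bar\calG$ is a homology isomorphism. The map $\bar\calE\to\bar\calG$ is pulled back from $\calE^0\to\calG$, so it is negligible. Let $\Psi$ be the fiber of $\calM\to\bar\calE$. It is also the fiber of a map $BC(\partial^hN)\to J$ whose restriction to $BC(W)$ is $\rho$.

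We first show that $\Psi$ is connected. By the proof of Proposition \ref{prop:negligible}, the fundamental group of the fiber of $\bar\calE\to\bar\calG$ is a quotient of a monomial module of type $(0,2)$. Its coinvariants vanish by Lemma \ref{lem:vanishing}. Hence $H_1(\calM)\cong H_1(\bar\calE)\cong H_1(\bar\calG)$. Now $\pi_1\bar\calE$ is a central extension of $\pi_1\calE^0$, and $\pi_1\calM$ maps onto the latter. So the image of $\pi_1\calM$ in $\pi_1\bar\calE$ is normal with abelian quotient, and by the statement on $H_1$ it is everything.

Write $\rho_i=\pi_i(\rho)$ and let $i\leq2u$. Since $\pi_iJ$ has trivial action and $\Rel_i$ has no coinvariants, Proposition \ref{prop:concordance} shows that $\pi_iBC(\partial^hN)$ and $\pi_iBC(W)$ have the same image in $\pi_iJ$. In particular $\rho_1$ is onto. The long exact sequence of $\Psi$ now gives equivariant short exact sequences
\[0\to Q_i\to\pi_i\Psi\to\Rel_i\to0\qquad(1\leq i\leq2u),\]
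in which $Q_i$ is an extension of two modules with trivial action. For $i<2u$ this extension is
\[0\to\coker\rho_{i+1}\to Q_i\to\ker\rho_i\to0.\]

We must show that $Q_i=0$ for $i<2u$. If not, let $j<2u$ be minimal with $Q_j\neq0$. Refine the Moore-Postnikov tower of $\calM\to\bar\calE$ to obtain a factorization
\[\calM\to Y\to\bar\calE\]
in which the fiber of the second map has homotopy groups $\Rel_i$ in degrees $i\leq j$, and no others. By Lemma \ref{lem:recognition}(iii) and Proposition \ref{prop:concordance}, the first map is admissible and the second is negligible. Proposition \ref{prop:tower} shows that $Y\to\bar\calG$ is a homology isomorphism in degrees $\leq2u$. Then so is $\calM\to Y$, and therefore $H_{j+1}(Y,\calM)=0$.

But the fiber of $\calM\to Y$ is $j$-connective with $\pi_j=Q_j$. So $H_{j+1}(Y,\calM)$ is the group of coinvariants of the abelianization of $Q_j$. This is non-zero, since $Q_j$ has a non-zero abelian quotient with trivial action. This contradiction proves the proposition.
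\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
We show that $BC(V)\to BC(V\times I^r)$ is $(e-4)$-connected. We may assume that $V$ is connected. Put $e=2l$, so that $2u=e-4$.

\emph{Smooth products.} Let $V=W=W_0\times I$. Multiplication by $I^r$ defines a functor $\Cob_\theta\to\Cob_{\theta\oplus\RR^r}$. It commutes with the maps to the $S_\bullet$-construction, up to the natural equivalence induced by projection. On $\calM_0$ it is the stabilization map. So we have a homotopy commutative square
\[\xymatrix{
BC(W)\ar[r]^-\rho\ar[d]&J(W)\ar[d]\\
BC(W\times I^r)\ar[r]^-\rho&J(W\times I^r).
}\]
By Genauer's theorem \cite{Gen}, in the form used in \cite{RS}, there is an equivalence of infinite loop spaces $\Omega^\infty\Sigma^\infty_+W\to\Omega B\Cob_\theta$. It sends a point $w\in W$ to the disk in $\theta_w$, viewed as an endomorphism of $\emptyset$. Multiplication by $I^r$ is an infinite loop map and takes disks to disks. Hence it is an equivalence on $\Omega B\Cob$, and the right-hand map is an equivalence. By Proposition \ref{prop:rho} the upper map is $(e-4)$-connected and the lower map is $(e+r-4)$-connected. The claim follows.

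\emph{Smooth manifolds.} For general $V$, let $W\subset V$ be the union of the handles of index $\leq2$ in a handle decomposition with one $0$-handle. Since $e\geq6$, general position shows that $W$ is of the form $W_0\times I$. By Theorem \ref{thm:disjunction}(iii), stabilization is bijective on $\Rel_i(V,W)$ for $i\leq e-2$. Now apply the five lemma.

\emph{Topological concordances.} We follow the argument of Burghelea-Lashof \cite{BL77}. Let $F_e$ be the fiber of $\TOP(e)/O(e)\to\TOP(e+1)/O(e+1)$; it is $e$-connected \cite[Essay V]{KS}. Smoothing theory gives a fiber sequence
\[\Gamma(V)\to BC^\DIFF(V)\to BC^\TOP(V),\]
where $\Gamma(V)$ is the space of sections, relative to $\partial V$, of a bundle over $V$ with fiber $F_e$. By \cite{BL77} it is compatible with stabilization, which on $\Gamma(V)$ is induced by fiberwise maps $F_e\to\Omega^rF_{e+r}$.

For $V=D^e$ the Alexander trick gives $\Omega^eF_e\simeq BC^\DIFF(D^e)$. By the smooth case, $F_e\to\Omega^rF_{e+r}$ is therefore $(2e-4)$-connected. So $\Gamma(V)\to\Gamma(V\times I^r)$ is $(e-4)$-connected, and the five lemma completes the proof.
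\end{proof}

\section{Examples and complements}\label{sec:examples}

\subsection{A lower bound}
The examples for Theorem \ref{thm:sharp} come from a theorem of Weiss \cite{Wei93} (see also \cite[Appendix A]{CS}): for $j\geq3$, the Milnor sphere in $\Theta_{4j-1}\cong\pi_{4j-1}(\TOP/O)$ does not lie in the Gromoll subgroup $\Gamma_3^{4j-1}$. By Morlet's equivalence, this subgroup is the image of $\pi_{4j-1}\bigl(\TOP(4j-4)/O(4j-4)\bigr)$; see \cite[section 2.1]{CS}.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Write $k=4j+t$ with $2\leq t\leq5$, so that $j\geq3$. Let $M=S^{4j}\times S^t$, and let $\gamma$ generate $\pi_{4j}(G/\TOP)$. Pull $\gamma$ back to $S^{4j}\times D^{t+1}$, realize it by Theorem \ref{thm:pipi}(i), and restrict to the boundary. This gives a closed manifold $B$ and a homotopy equivalence $B\to M$ whose normal invariant restricts to $\gamma$ on $S^{4j}$. Let $f\colon M\to B$ be a homotopy inverse. As $M$ is simply connected, $f$ stably fibers by \cite[Proposition 5.1]{Ste}.

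Suppose that $f_{4j-4}$ fibers. Then the vertical tangent bundle is a $\TOP(4j-4)$-bundle which represents the stable bundle $TM-f^*TB$. Restricting to $S^{4j}$, we see that the image of $\gamma$ in $\pi_{4j}B\TOP=\pi_{4j-1}\TOP$ comes from $\pi_{4j-1}\TOP(4j-4)$. Its further image in $\pi_{4j-1}(\TOP/O)$ is the Milnor sphere, up to sign. This contradicts Weiss's theorem.

So $f_n$ does not fiber for any $n\leq4j-4=k-t-4$. This range includes $k-9$, and it includes $k-6$ if $t=2$.
\end{proof}

\subsection{Closed fibers}
Restricting a fibering of $f_{k+6}$ to the boundary gives the following.

\begin{cor}
Let $f\colon M\to B$ be as in Theorem \ref{thm:existence}, with $M$ closed. If the fibers of $p$ are finitely dominated and $\Wall(p)$ and $o(f)$ vanish, then $M\times S^{k+5}\to B$ is homotopic to the projection of a bundle of closed manifolds.
\end{cor}

\subsection{Non-smoothable manifolds}
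The proof of Theorem \ref{thm:existence} uses the vector bundle structure only on the homotopy fiber of $f$. Without any such hypothesis we have a weaker bound.

\begin{prop}\label{prop:nonsmooth}
Let $f\colon M\to B$ be a map from a compact topological $m$-manifold to a closed $k$-manifold, $k\geq1$. If $f$ stably fibers, then $f_{2m+k+8}$ fibers.
\end{prop}

\begin{proof}
The map $B\TOP(m)\to B\TOP$ is $m$-connected \cite{KS,FQ}. So every stable bundle over $M$ is represented by an $\RR^m$-bundle. Coning off its fiberwise one-point compactification gives a $D^{m+1}$-bundle in the same stable class. Choose such disk bundles $\nu$ for $-TM$ and $\xi$ for $TM$.

The composite of a disk bundle with a bundle of compact manifolds is again a bundle of compact manifolds. Hence the total space $M'$ of $\nu$ stably fibers over $B$. It is stably parallelizable, so $M'\times D^{k+6}$ fibers by Theorem \ref{thm:existence}. Then so does the total space of the pull-back of $\xi$ to $M'\times D^{k+6}$. This is a stably trivial $D^n$-bundle over $M$, with $n=2m+k+8$. It is trivial, because $\TOP(D^n)\simeq\TOP(S^{n-1})$ and $B\TOP(S^{n-1})\to B\TOP$ is $(n-1)$-connected.
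\end{proof}

\section{Comparison with earlier estimates}\label{sec:comparison}

The estimate in \cite[Theorem 4.3]{Ste} concerns the composite of a homotopy equivalence with a bundle projection, under smoothability assumptions. It allows bases with boundary, which we do not treat. When all manifolds are closed, it requires more than $\dim M$ stabilizations. For a simple homotopy equivalence of closed smoothable $k$-manifolds, \cite[Proposition 5.1]{Ste} gives $\max\{2k+6,3k+2\}$. Theorem \ref{thm:existence} replaces both numbers by $k+6$, and it needs no bundle to start from.

Igusa's theorem \cite{Igu} says that $C(V)\to C(V\times I)$ is $j$-connected for $\dim V\geq\max\{2j+7,3j+4\}$, and by \cite{BL77} it carries over to topological concordances of smooth manifolds. It can be used in place of Theorem \ref{thm:stability} in the proof of Proposition \ref{prop:destab}, with no parity condition. Independently of sections \ref{sec:homology} to \ref{sec:stability}, the conclusion of Theorem \ref{thm:existence} therefore also holds when
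\[n\geq k+2\quad\text{and}\quad\dim M+n\geq\max\{3k+6,4k+2\}.\]
In particular, $k+2$ stabilizations suffice once $\dim M$ is large compared with $k$.

Finally, the lower bound in \cite[Proposition 6.2]{Ste} is conditional on the vanishing of high rational Pontryagin classes of $\TOP(n)$-bundles, which Weiss \cite{Wei21} has since disproved. Theorem \ref{thm:sharp} is unconditional.

\end{document}
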